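# Mass formulas for Ekedahl–Oort strata in families of abelian varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

We establish two asymptotic results, a Mass Formula and a Counting Theorem, for the reduction modulo a large prime of a family of abelian varieties.

We begin with the strata. Let $\mathcal A_g$ be the moduli space of principally polarized abelian varieties of dimension $g$ with symplectic level 3 structure. In characteristic $p$ the $p$-torsion group scheme takes $2^g$ forms, and these divide $\mathcal A_g$ into the *Ekedahl–Oort strata* [O]. The strata are indexed by the sequences $g\ge\nu_1>\dots>\nu_r>0$, and the codimension is $\sum\nu_i$. Ekedahl and van der Geer [EG] expressed the class $[\bar S]$ of a closed stratum as a polynomial in the Chern classes $\lambda_i$ of the Hodge bundle, with coefficients depending on $p$.

A *generic family* is a smooth connected variety $X^\circ$ of dimension $d\ge1$ over $\bar{\mathbf Q}$, together with a generically finite morphism to $\mathcal A_g$ whose monodromy is Zariski dense in $\mathrm{Sp}_{2g}$. Choose a smooth projective compactification $X$, with normal crossing boundary, which maps to a smooth toroidal compactification $\tilde{\mathcal A}_g$. For a stratum $S$ of codimension $d$, the *expected mass* is
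$$M_p(S):=\int_X[\bar S].$$
An isolated point $x$ of the inverse image of $\bar S$ in $X^\circ\bmod p$ has an intersection multiplicity $i(x)\ge1$.

**Examples**

(i) Let $X^\circ=\mathcal A_g$ and let $S$ be the superspecial locus. Then $M_p(S)$ is exactly the number of superspecial points. This is the mass formula of Eichler and Deuring when $g=1$. For general $g$ see [Ek].

(ii) Let $d=1$ and let $\bar S$ be the non-ordinary locus. Then $M_p(S)=(p-1)\deg\lambda_1$ counts the zeros of the Hasse invariant. Igusa [Ig] controlled their multiplicities for the Legendre family by a differential equation. Cavalieri and Pries [CP] gave mass formulas for one-dimensional families of cyclic covers of the line.

(iii) The moduli space $\mathcal M_g$ of curves, with level structure, is a generic family with $d=3g-3$. A chain of supersingular elliptic curves lies over every closed stratum, and for $g\ge3$ such chains move in families. The intersection with $\bar S$ is therefore never proper at the boundary. For the role of the boundary in existence questions for smooth curves, see [Pr].

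Once $d>1$, it is not clear that $M_p(S)$ counts any member of the family. All of the mass might come from the boundary.

**Question**: *Does the mass formula extend to an arbitrary generic family? In particular, do the classes of [EG] count smooth curves?*

The answer is yes, asymptotically in $p$. Put $k=\bar{\mathbf F}_p$. For an open set $U\subset X^\circ$, write $U(S)$ and $U(\bar S)$ for the sets of points of $U(k)$ lying over $S$ and over $\bar S$.

**Theorem 8 (Mass Formula).** *A generic family has a dense open subset $U$, defined over $\bar{\mathbf Q}$, such that the following hold for all large $p$ and every stratum $S$ of codimension $d$.*

(1) *The set $U(\bar S)$ is finite, $M_p(S)>0$, and*
$$\sum_{x\in U(\bar S)}i(x)=\bigl(1+O(1/p)\bigr)\,M_p(S).$$

(2) *The points on any hypersurface section of $X_k$ of degree $\delta$ contribute at most $C\delta p^{-1}M_p(S)$ to this sum. Consequently $U(\bar S)$ has at least $p^d/C$ elements. Here $C$ does not depend on $p$ or on the hypersurface.*

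By (2), the open set $U$ may be replaced by any smaller one. Thus, for large $p$, every closed stratum of codimension $3g-3$ contains the Jacobians of at least $p^{3g-3}/C$ smooth curves of genus $g$.

For the following strata the multiplicities can be removed. For $1\le a\le g$, let $S_a$ be the stratum with index $(g,g-1,\dots,g-a+1)$. The closure of $S_1$ is the locus of $p$-rank zero.

**Theorem 9 (Counting Theorem).** *Assume that $d=\operatorname{codim}S_a$. Then both $\#U(S_a)$ and $\#U(\bar S_a)$ are asymptotic to $M_p(S_a)$ as $p\to\infty$. In particular, if $d=g$, the number of fibres of $p$-rank zero over $U(k)$ is asymptotic to $p^{g(g+1)/2}\int_X\lambda_g$.*

Corollary 10 makes the case $a=3$ explicit for $\mathcal M_g$.

Both theorems rest on an inequality of Łojasiewicz type (Theorem 4). Roughly, it says that along an arc approaching the boundary, the equations of $\bar S$ vanish at most $C$ times as fast as the equation of the boundary, with $C$ independent of $p$.

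The model for Theorem 8 is Hrushovski's twisted Lang–Weil estimate [Hr], where a fixed correspondence is intersected with the graph of Frobenius and the boundary is shown to contribute a term of lower order. The use of valuation rings carrying a limit of Frobenius maps also comes from [Hr]. Our transversality input is the Ax–Schanuel theorem of [BCFN], combined with a stratification argument of the kind used in [BU]. Urbanik and Yang [UY] obtained non-density results, over varying $p$, for positive-dimensional unlikely intersections in $\mathcal M_g$. Here the dimensions are complementary, and the task is to produce isolated points and count them. Other borrowed ideas are credited where they occur.

Our constants are not effective. Moreover, for strata other than the $S_a$ we do not separate $S$ from its boundary, so the following remains open.

**Problem.** *Is $\#U(S)$ asymptotic to $M_p(S)$ for every stratum $S$ of codimension $d$?*

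Section 1 is devoted to Theorem 4, and Section 2 to Theorems 8 and 9.

**Notation.** Put $n=g(g+1)/2$. Objects defined over $\bar{\mathbf Q}$ are spread out and reduced at any prime above $p$. The letter $C$ denotes positive constants independent of this prime.

On $X$ we have the symplectic bundle $H$, the canonical extension of $H^1_{dR}$, and its Lagrangian Hodge subbundle $E$ [FC]. In characteristic $p$ the Verschiebung gives a surjection
$$V:H\to E^{(p)}$$
with Lagrangian kernel. It is defined on all of $X_k$ ([EG], [GK]). Over $X^\circ$ it is horizontal for the Gauss–Manin connection on $H$ and the canonical connection on $E^{(p)}$.

A *flag in $H$* is a chain of subspaces stable under $\perp$. A flag in $E$ is regarded as a flag in $H$ by adding the orthogonal complements. For $W\subset E$ put $D(W)=V^{-1}(W^{(p)})$. For a flag $c$ in $E$, let $D(c)$ be the flag in $H$ formed by the $D(W)$ and $D(W)^\perp$ for $W\in c$.

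We write $Y_\tau\to X$ and $B_\tau\to X$ for the bundles of flags of type $\tau$ in $E$ and in $H$. The bundles of complete flags are $Y$ and $B$. Put
$$N=\dim Y=d+g(g-1)/2.$$
Over $X^\circ$ the connection defines *horizontal* tangent vectors of $B_\tau$. Since a Frobenius pull-back of a subbundle is horizontal,

$(*)$ *the differential of $D:Y_\tau\to B_\tau$ takes horizontal values.*

An *arc* is a $k[[t]]$-point. For an arc $y$, we let $\operatorname{ord}(y)$ be the largest $m$ such that $y$ is constant modulo $t^m$. We let $\operatorname{ord}_y\Delta$ be the order of a divisor $\Delta$ along $y$.

## §1. An inequality along arcs

**Proposition 1.** *There is a dense open set $U\subset X^\circ$ with the following property. Let $\Theta\subset B_\tau|_U$ be the locus of flags having a given relative position with $E$, and let $e$ be its codimension. Then $\Theta$ is a finite disjoint union of smooth locally closed subvarieties $T$ over $\bar{\mathbf Q}$ such that, at every point of $T$, the horizontal vectors tangent to $T$ form a space of dimension at most $\max(0,d-e)$.*

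*Proof.* We may assume that $X^\circ\to\mathcal A_g$ is quasi-finite.

(a) A very general point $x\in X^\circ(\mathbf C)$ has Mumford–Tate group $\mathrm{GSp}_{2g}$. Let $X'$ be an irreducible subvariety of positive dimension through $x$. By [An], the connected algebraic monodromy group of its smooth locus is normal in $\mathrm{Sp}_{2g}$. It is not trivial, because the period map of $X'$ is not constant. Hence it is $\mathrm{Sp}_{2g}$.

(b) Let $\mathcal P\to X^\circ$ be the bundle of symplectic frames of $H$. In this setting [BCFN, Theorem A] states the following. Let $W\subset\mathcal P$ be an irreducible subvariety, and let $\mathcal W\subset W$ be an irreducible analytic subvariety contained in a horizontal leaf. If
$$\dim W<\dim\mathcal W+\dim\mathrm{Sp}_{2g},$$
then the image of $\mathcal W$ lies in a subvariety of $X^\circ$ over which the differential Galois group is smaller than $\mathrm{Sp}_{2g}$.

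Let $T\subset\Theta$ be an irreducible subvariety dominating $X^\circ$. On a dense open subset of $T$, the horizontal tangent vectors form an integrable distribution, say of rank $r$. Suppose that $r>\max(0,d-e)$. Take a local integral manifold through a point lying over a very general $x$, and lift it to a leaf of $\mathcal P$. Call the lift $\mathcal W$, and let $W$ be the closure of the inverse image of $T$. The inequality above holds, and the image of $\mathcal W$ has dimension $r>0$. This contradicts (a).

(c) So the desired bound holds on a dense open subset of every irreducible subvariety of $\Theta$ which dominates $X^\circ$. A subvariety which does not dominate is removed by shrinking $X^\circ$. There are finitely many $\Theta$, and we conclude by noetherian induction. Q.E.D.

From now on we fix such a $U$, small enough that it is the complement of an ample divisor $\partial\subset X$.

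For complete flags $c,c'$ in a symplectic space, let $\operatorname{dist}(c,c')$ be the length of their relative position. For a Lagrangian $L$, let $\operatorname{pr}_Lc'$ be the complete flag which $c'$ cuts out on $L$. We use two standard facts (cf. [AB, Chapter 5]). First,
$$\operatorname{dist}(c,c')=\operatorname{dist}(c,\operatorname{pr}_Lc')+\operatorname{dist}(\operatorname{pr}_Lc',c')\quad\text{if } L\in c.\tag{1}$$
Second, the orbit of $L$ under the stabilizer of $c'$ has dimension $\operatorname{dist}(\operatorname{pr}_Lc',c')$.

The next lemma adapts the canonical filtration of Oort [O] and the algorithm of Bédard [Bé]. We need it for a map $D$ which is not assumed to be injective.

**Lemma 2.** *Let $H$ be a symplectic space of dimension $2g$ over a field, and let $E$ be a Lagrangian. Let $W\mapsto D(W)$ be an inclusion-preserving map from subspaces of $E$ to subspaces of $H$, with $\dim D(W)=g+\dim W$ and $D(0)$ Lagrangian. Suppose that $\operatorname{dist}(c,D(c))\le l$ for some complete flag $c$ in $E$. Then there is a flag $\mathfrak c$ in $E$ such that*

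(1) *$D(\mathfrak c)$ cuts out $\mathfrak c$ on $E$;*

(2) *the orbit of $E$ under the stabilizer of $D(\mathfrak c)$ has dimension at most $l$.*

*Proof.* (a) Put $\mathfrak c_0=\{0,E\}$, and let $\mathfrak c_{j+1}$ be the flag cut out on $E$ by $D(\mathfrak c_j)$. By induction $\mathfrak c_{j+1}$ refines $\mathfrak c_j$. So the sequence stabilizes at a flag $\mathfrak c$ with the first property.

(b) Suppose that $\mathfrak c$ has $s$ graded pieces. The graded pieces of $D(\mathfrak c)$ form $s$ dual pairs. In each pair, the two subspaces induced by $E$ are annihilators of each other, so at least one of them is non-zero. By (a), exactly $s$ of the induced subspaces are non-zero. Hence each of them is either zero or the whole graded piece.

Choosing a symplectic basis adapted to $E$ and $D(\mathfrak c)$, we see that $E$ is fixed by a Levi subgroup of the stabilizer of $D(\mathfrak c)$. The orbit of $E$ under this stabilizer is therefore its orbit under the stabilizer of any complete flag refining $D(\mathfrak c)$.

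(c) If two complete flags in $E$ differ in a single member, their images under $D$ are at distance at most 1. Hence $D$ does not increase distances. Put $c_0=c$ and $c_{j+1}=\operatorname{pr}_ED(c_j)$. By (1),
$$\operatorname{dist}(c_{j+1},D(c_{j+1}))\le\operatorname{dist}(c_{j+1},D(c_j))+\operatorname{dist}(c_j,c_{j+1})=\operatorname{dist}(c_j,D(c_j)).$$
Thus $\operatorname{dist}(c_{j+1},D(c_j))\le l$ for all $j$. Since $c_j$ refines $\mathfrak c_j$, the flag $D(c_j)$ refines $D(\mathfrak c)$ for large $j$. For such $j$, by (b), the orbit has dimension $\operatorname{dist}(c_{j+1},D(c_j))\le l$. Q.E.D.

We next describe a passage to the limit. Let $p_i\to\infty$ be primes, let $\mu_i$ be positive integers, and put $O_i=\bar{\mathbf F}_{p_i}[[t]]$. Fix a non-principal ultrafilter. Limits, and the phrase "almost all $i$", refer to it. The ultraproduct $O$ of the $O_i$ is a valuation ring containing $\bar{\mathbf Q}$, and
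$$\mathfrak q=\{(f_i):\ \operatorname{ord}_t(f_i)/\mu_i\to\infty\}$$
is a prime ideal. Let $R=O/\mathfrak q$. This is again a valuation ring, and we call its fraction field $K$.

The $p_i$-th power maps preserve $\mathfrak q$, so they induce an endomorphism $\sigma$ of $R$. In general $\sigma$ is not injective. A sequence of arcs on the reductions of a fixed projective variety defines an $R$-point of that variety, and hence a $K$-point.

**Lemma 3.** *Let $T\subset(Y_\tau\times_XB_\tau)|_U$ be a smooth locally closed subvariety over $\bar{\mathbf Q}$. Assume that no non-zero tangent vector of $T$ has horizontal image in $B_\tau$. Let $y_i\in Y_\tau(O_i)$ be arcs such that the $K$-point defined by $(y_i,D(y_i))$ lies on $T$. Then $\operatorname{ord}(y_i)/\mu_i\to\infty$.*

*Proof.* Put $r=\dim Y_\tau$. Choose an affine open subset of $Y_\tau\times_XB_\tau$ which contains the $R$-point. We may assume that it lies over an open subset of $Y_\tau$ with étale coordinates $u_1,\dots,u_r$, and that $\partial$ has a single equation on it. Lift $\partial/\partial u_a$ to the vector field $\nabla_a$ whose image in $B_\tau$ is horizontal. It has poles only over $\partial$.

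By the assumption on $T$, there are regular functions $f_1,\dots,f_r$ on the affine set, defined over $\bar{\mathbf Q}$ and vanishing on $T$, such that $J=\det(\nabla_af_b)$ is non-zero at the $K$-point.

In characteristic $p_i$ put $F_b(y)=f_b(y,D(y))$. For almost all $i$ these functions are regular at $y_i(0)$, because $D$ is a morphism on all of $Y_\tau$. By $(*)$, their Jacobian determinant is $J(y,D(y))$. Let $e_i$ be its order along $y_i$, and put $m_i=\min_b\operatorname{ord}_tF_b(y_i)$. At the $K$-point the $f_b$ vanish, while $J$ and the equation of $\partial$ do not. Hence $m_i/\mu_i\to\infty$, and $e_i/\mu_i$ is bounded.

In particular $m_i>2e_i$ for almost all $i$. Hensel's lemma then gives an arc $y_i'\equiv y_i\pmod{t^{m_i-e_i}}$ on which all $F_b$ vanish and the Jacobian is not identically zero. The locus where all $F_b$ vanish and the Jacobian does not is étale over $\bar{\mathbf F}_{p_i}$, so it is a finite set. It contains the generic point of $y_i'$. Therefore $y'_i$ is constant, and $\operatorname{ord}(y_i)\ge m_i-e_i$. Q.E.D.

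Proposition 1 and the two lemmas yield the inequality.

**Theorem 4.** *There is a constant $C$ such that the following holds for all large $p$. Let $x$ be a non-constant arc on $X_k$ which is not contained in $\partial$. Let $c$ and $c'$ be complete flags in $x^*E$ and $x^*H$ with $\operatorname{dist}(c,c')\le n-d$ over $k((t))$. If $D(c)\equiv c'\pmod{t^m}$, then*
$$m\le C\bigl(\operatorname{ord}(x)+\operatorname{ord}_x\partial\bigr).$$

*Proof.* Suppose not. Then there are primes $p_i\to\infty$ and data $x_i,c_i,c'_i,m_i$ such that $m_i/\mu_i\to\infty$, where
$$\mu_i=\operatorname{ord}(x_i)+\operatorname{ord}_{x_i}\partial .$$
Form $R$, $K$ and $\sigma$ with these $\mu_i$. The $x_i$ define an $R$-point of $X$. Its $K$-point lies in $U$, because $\operatorname{ord}_{x_i}\partial\le\mu_i$. The Verschiebung maps give a surjection $V:H_R\to\sigma^*E_R$ with Lagrangian kernel.

Since $R$ is a valuation ring, the subspaces of $H_K$ correspond bijectively to the direct summands of $H_R$. So the formula $D(W)=V^{-1}(\sigma^*W)$ defines a map on the subspaces of $E_K$, and it satisfies the hypotheses of Lemma 2. The limit flags satisfy $D(c)=c'$ over $R$. The condition $\operatorname{dist}\le n-d$ is closed, so it holds for $(c,c')$ over $K$. Let $\mathfrak c$ be the flag given by Lemma 2 with $l=n-d$, and let $\tau$ be its type.

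The Lagrangian Grassmannian has dimension $n$. Hence the relative position of $D(\mathfrak c)$ and $E$ defines a locus $\Theta\subset B_\tau|_U$ of codimension at least $d$. By Proposition 1, the $K$-point $D(\mathfrak c)$ lies on a smooth subvariety $T\subset\Theta$ with no non-zero horizontal tangent vector. Intersection with $E$ is a morphism $T\to Y_\tau$. Its graph satisfies the assumption of Lemma 3, and it contains $(\mathfrak c,D(\mathfrak c))$.

Lift $\mathfrak c$ from $R$ to $O$. This gives arcs $y_i\in Y_\tau(O_i)$ lying over the $x_i$. Lemma 3 shows that $\operatorname{ord}(y_i)/\mu_i\to\infty$. But $\operatorname{ord}(y_i)\le\operatorname{ord}(x_i)\le\mu_i$, a contradiction. Q.E.D.

## §2. Mass formulas

We first describe the strata by flags, following [EG].

Fix a symplectic space $H_0$ over $k$ and a Lagrangian $E_0$, with stabilizer $P$. Let $\mathcal V$ be the variety of surjections $H_0\to E_0^{(p)}$ with Lagrangian kernel. The group $P$ has $2^g$ orbits on $\mathcal V$. The triple $(H,E,V)$ defines a morphism $\tilde{\mathcal A}_{g,k}\to[\mathcal V/P]$ which is smooth on $\mathcal A_{g,k}$. The strata are the inverse images of the orbits ([O], [MW], [EG], [GK]). The class $[\bar S]$ in the definition of $M_p(S)$ is the pull-back of the equivariant class of the orbit closure.

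Let $\mathrm{LG}$ be the Lagrangian Grassmannian. Let $\nu$ index a Schubert cell $\Omega_\nu(c)\subset\mathrm{LG}$ of codimension $d$, taken relative to a complete flag $c$. Define $\Sigma_\nu\subset Y\times_XB$ to be the closure of
$$\{(c,\operatorname{pr}_Lc):\ L\in\Omega_\nu(c)\}.$$
It is a bundle of Schubert varieties over $Y$. It has codimension $N$ and dimension $g^2$, and $\operatorname{dist}(c,c')\le n-d$ on it.

These relative positions are minimal on the side of the conjugate flag, whereas the final elements of [EG] are minimal on the side of the Hodge flag. Both parametrizations occur in [PWZ]. With our choice the intersection number has order exactly $p^N$, which is what allows it to dominate the boundary.

By [Fu 2], the class of $\Sigma_\nu$ is a universal polynomial $P_\nu(\xi;\eta)$ of degree $N$ in
$$\xi_i=c_1(c_i/c_{i-1}),\qquad\eta_i=c_1(c'_{g+i}/c'_{g+i-1})\qquad(1\le i\le g).$$
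Let $Q_\nu$ be the polynomial in the Chern classes of a bundle of rank $g$ which is obtained by pushing $P_\nu(0;\eta)$ down from its flag bundle. Each fibre of $\Sigma_\nu\to Y$ maps birationally onto $\bar\Omega_\nu$. Hence
$$Q_\nu(\mathcal L^*)=[\bar\Omega_\nu]\quad\text{on } \mathrm{LG},$$
where $\mathcal L$ is the tautological bundle.

**Proposition 5.** *We have $\int_XQ_\nu(E)>0$.*

*Proof.* The argument uses pull-push forms, as in [TT]. The number in question is the integral over $X^\circ(\mathbf C)$ of the corresponding Chern form of the Hodge metric ([Mu], [Ko, Theorem 5.20]).

Fix $x\in X^\circ(\mathbf C)$ and trivialize $H$ near $x$ by the connection. Let $o\in\mathrm{LG}$ be the period of $x$, and let $G_c$ be the compact form of $\mathrm{Sp}_{2g}$ attached to $o$. At $o$, the curvature of the Hodge metric on $\mathcal L$ is the negative of the curvature of the $G_c$-invariant metric. So at $x$ our Chern form is the pull-back of the unique $G_c$-invariant form $\omega$ in the class $[\bar\Omega_\nu]$.

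Let $B_0$ be the variety of complete flags, with its $G_c$-invariant volume form of total mass 1. Put
$$I=\{(L,c):\ L\in\Omega_\nu(c)\}\subset\mathrm{LG}\times B_0 .$$
Pull the volume form back to $\bar I$ and integrate along the fibres of $\bar I\to\mathrm{LG}$. The result is an invariant form in the class $[\bar\Omega_\nu]$, so it is $\omega$.

Let $\Theta\subset B|_{X^\circ}$ be the locus where $E\in\Omega_\nu(c)$. The value of the Chern form at $x$ is thus the integral over $\Theta_x$ of a non-negative density. This density is positive wherever the local projection $\Theta\to B_0$ is étale, that is, wherever $\Theta$ has no non-zero horizontal tangent vector. Since $\Theta$ has codimension $d$, Proposition 1 shows that its general point has this property. Hence the Chern form is non-negative everywhere and positive somewhere. Q.E.D.

Let $Z_\nu\subset\Sigma_{\nu,k}$ be the subscheme defined by $c'=D(c)$. It is the inverse image of the diagonal of $B\times_XB$, which is regularly embedded of codimension $g^2$. By [Fu 1, §6.1] it carries the zero-cycle class
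$$z_\nu=\{c(\mathcal T)\cap s(Z_\nu,\Sigma_{\nu,k})\}_0.\tag{2}$$
Here $\mathcal T$ is the pull-back of $T_{B/X}$ by $(c,c')\mapsto c'$, so $\mathcal T$ does not depend on $p$.

**Proposition 6.** *We have*
$$\deg z_\nu=p^N\int_XQ_\nu(E)+O(p^{N-1}).$$
*For large $p$ and each stratum $S$ of codimension $d$, there are an index $\nu$ and an integer $\gamma\ge1$ with the following properties.*

(1) *The image of $Z_\nu$ in $X^\circ_k$ is the inverse image of $\bar S$.*

(2) *$\deg z_\nu=\gamma M_p(S)$.*

(3) *If $x\in X^\circ(k)$ is an isolated point of that image, the part of $z_\nu$ over $x$ has degree $\gamma\,i(x)$.*

*Proof.* (a) The class $z_\nu$ is also the refined pull-back of $[\Sigma_\nu]$ by the section $c\mapsto(c,D(c))$. This section pulls $\eta_i$ back to $p\xi_i$. Hence the image of $z_\nu$ in $X$ is the push-forward of $P_\nu(\xi;p\xi)$. It has the form
$$p^NQ_\nu(E)+(\text{terms of lower degree in }p),\tag{3}$$
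whose coefficients are universal polynomials in the $\lambda_i$. This proves the first assertion.

(b) Perform the same construction on $\mathcal V$. The map $(V,c)\mapsto(c,D(c))$ is smooth with irreducible fibres, since each fibre is a torsor under a Borel subgroup of $\mathrm{GL}_g$. So the inverse image of the Schubert variety is an integral subvariety of $\mathcal V\times\mathrm{Fl}(E_0)$ of codimension $N$. Its image in $\mathcal V$ is closed, irreducible and $P$-stable, and is therefore the closure of one orbit. Its push-forward as a cycle is $\gamma_\nu$ times that orbit closure, where $\gamma_\nu\ge0$. The class of this cycle is (3).

(c) Pull these classes back to $\tilde{\mathcal A}_{g,k}$, and pair them with the monomials in the $\lambda_i$ of complementary degree. By the proportionality theorem [Mu], the Chern numbers of $E$ are a fixed non-zero multiple of those of $\mathcal L^*$ on $\mathrm{LG}$. The Schubert classes $Q_\nu(\mathcal L^*)$ are linearly independent. Hence, for large $p$, the classes (3) are linearly independent.

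It follows that every $\gamma_\nu$ is positive, and that distinct indices $\nu$ give distinct orbits of codimension $d$. There are as many strata of codimension $d$ as Schubert cells of codimension $d$. So every $S$ arises from some $\nu$, and we put $\gamma=\gamma_\nu$. The three properties follow from (b), because refined pull-backs commute with each other and with proper push-forward [Fu 1, Chapter 6]. Q.E.D.

Fix $\nu$ and drop it from the notation. For large $p$, the image of $Z$ in $U_k$ is finite. Indeed, otherwise there would be an arc in $Z$ whose image is a non-constant arc in $U_k$, and Theorem 4 would fail for large $m$.

Let $b:\Sigma'\to\Sigma_k$ be the normalized blow-up of $Z$, and let $\mathcal E=\sum m_j\mathcal E_j$ be its exceptional divisor. By (2), the degree of $z$ is the sum over $j$ of the *contributions*
$$\kappa_j=m_j\sum_{r=0}^{g^2-1}c_r(\mathcal T)\,(-\mathcal E)^{g^2-1-r}\cdot\mathcal E_j .$$
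For $x\in U(\bar S)$, the contributions of the $\mathcal E_j$ lying over $x$ add up to $\gamma\,i(x)$. Every other $\mathcal E_j$ lies over $\partial$.

Fix a sufficiently ample class $M$ on $Y$. We say that an effective $\mathbf Q$-divisor $\Delta$ on $Y_k$ has *size at most $\delta$* if $\delta M-\Delta$ is nef.

**Lemma 7.** *Let $\Delta$ have size at most $\delta$. Let $J$ be a set of indices such that $m_j\le\operatorname{ord}_{\mathcal E_j}\Delta$ for all $j\in J$. Then*
$$\Bigl|\sum_{j\in J}\kappa_j\Bigr|\le C\delta p^{N-1}.$$

*Proof.* The ideal of the diagonal of $B\times_XB$ becomes globally generated after a fixed twist. The map $D$ pulls a fixed line bundle on $B$ back to $L_1\otimes L_2^{p}$, where $L_1$ and $L_2$ are fixed line bundles on $Y$. So there is a fixed very ample class $A$ on $\Sigma$ such that the ideal of $Z$, twisted by $G=A+pM$, is globally generated. Hence $G'=G-\mathcal E$ is nef on $\Sigma'$.

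A fixed twist of $\mathcal T$ is globally generated. Hence $|c_r(\mathcal T)\cdot\alpha|\le C\,A^r\cdot\alpha$ for every effective $r$-cycle $\alpha$ (cf. [Fu 1, Example 12.1.7]). The same inequality holds for limits of such cycles.

Put $\mathcal E_J=\sum_{j\in J}m_j\mathcal E_j$, and expand the powers of $-\mathcal E=G'-G$. It suffices to bound the numbers $A^rG^sG'^{\,u}\cdot\mathcal E_J$ with $r+s+u=g^2-1$. The classes $A$, $G$, $G'$ and $M$ are nef, and the divisors $\Delta-\mathcal E_J$ and $G-G'$ are effective. Therefore
$$A^rG^sG'^{\,u}\cdot\mathcal E_J\le\delta\,A^rG^sG'^{\,u}M\le\delta\,(A+pM)^{g^2-1}M .$$
Since $M$ comes from $Y$, we have $M^{N+1}=0$. The right-hand side is thus $O(\delta p^{N-1})$. Q.E.D.

To apply Theorem 4 to $\mathcal E_j$, we take an arc in $\Sigma'$ which meets $\mathcal E_j$ transversally at a general point. It gives a triple $(x,c,c')$ with $D(c)\equiv c'\pmod{t^{m_j}}$, and it computes $\operatorname{ord}_{\mathcal E_j}$ on any finite collection of ideals given in advance. We call it a *test arc*.

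**Theorem 8.** *The following hold for all large $p$ and every stratum $S$ of codimension $d$.*

(1) *The set $U(\bar S)$ is finite, $M_p(S)>0$, and*
$$\sum_{x\in U(\bar S)}i(x)=\bigl(1+O(1/p)\bigr)\,M_p(S).$$

(2) *The points on any hypersurface section of $X_k$ of degree $\delta$ contribute at most $C\delta p^{-1}M_p(S)$ to this sum. Consequently $U(\bar S)$ has at least $p^d/C$ elements.*

*Proof of (1)*: Choose $\nu$ and $\gamma$ as in Proposition 6. We have already seen that $U(\bar S)$ is finite. By Propositions 5 and 6,
$$\gamma M_p(S)=\deg z\ge p^N/C.\tag{4}$$

Suppose that $\mathcal E_j$ lies over $\partial$. For a test arc, $x(0)$ lies on $\partial$, so $\operatorname{ord}(x)\le\operatorname{ord}_x\partial$. Theorem 4 gives $m_j\le C\operatorname{ord}_{\mathcal E_j}\partial$. By Lemma 7, these divisors together contribute $O(p^{N-1})$. Hence
$$\gamma\sum_{x\in U(\bar S)}i(x)=\gamma M_p(S)+O(p^{N-1}),$$
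and the formula follows from (4).

*Proof of (2)*: Let $\Delta$ be the hypersurface section. Suppose that $\mathcal E_j$ lies over a point of $\Delta\cap U_k$. For a test arc we have $\operatorname{ord}_x\partial=0$ and $\operatorname{ord}(x)\le\operatorname{ord}_x\Delta$. So $m_j\le C\operatorname{ord}_{\mathcal E_j}\Delta$ by Theorem 4. The first assertion follows from Lemma 7 and (4).

Any $s$ points of $X_k$ lie on a hypersurface section of degree $O(s^{1/d})$. Applying the first assertion to all of $U(\bar S)$, and comparing with (1), we get $s^{1/d}\ge p/C$ for $s=\#U(\bar S)$. Q.E.D.

We turn to the strata $S_a$. For $x\in X^\circ(k)$ put $K_x=E_x\cap\ker V$. Its dimension $a(x)$ is the $a$-number of the fibre.

**Theorem 9.** *Assume that $d=\operatorname{codim}S_a$. Then both $\#U(S_a)$ and $\#U(\bar S_a)$ are asymptotic to $M_p(S_a)$ as $p\to\infty$. In particular, if $d=g$, the number of fibres of $p$-rank zero over $U(k)$ is asymptotic to $p^{g(g+1)/2}\int_X\lambda_g$.*

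*Proof.* Write $c=(E_1\subset\dots\subset E_g)$, and use the Schubert cell $\Omega(c)=\{L:\ L\cap E=E_a\}$. Its closure is $\{L\supset E_a\}$, which has codimension $d$.

Let $\Sigma^\circ\subset\Sigma$ be the open subset where $L=c'_g$ lies in $\Omega(c)$. By (1), on $\Sigma^\circ$ we have $c'=\operatorname{pr}_Lc$. Explicitly,
$$c'_i=E_i\quad(i\le a),\qquad c'_{g+j}=L+E_{j+a}\quad(0\le j\le g-a).\tag{5}$$
It follows that also $c=\operatorname{pr}_Ec'$. So this relative position is a final element in the sense of [EG], namely the one attached to $S_a$. By [EG], the corresponding open flag stratum is finite étale over $S_a$. Its degree is the number $\gamma$ of Proposition 6.

(a) *Good points.* Let $\mathrm{Gr}\to X$ be the bundle of subspaces $W\subset E$ of dimension $a$. It has codimension $d$ in the bundle of isotropic subspaces of $H$ of dimension $a$. By Proposition 1 there is a fixed divisor $\Delta_0\subset\mathrm{Gr}$ outside which $\mathrm{Gr}$ has no non-zero horizontal tangent vector.

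Call $x\in U(\bar S_a)$ *good* if $a(x)=a$ and $K_x\notin\Delta_0$, and *bad* otherwise.

**Claim.** *A good point $x$ lies over $S_a$, and $i(x)=1$.*

Indeed, every point of $Z$ over $x$ has $E_a=K_x$, so it lies in $\Sigma^\circ$. Hence $x$ lies over $S_a$, and there are $\gamma$ such points. Let $v$ be a tangent vector of $Z$ at one of them. By $(*)$, the flag $c'$ is horizontal along $v$, and so is its member $c'_a=E_a$. Since $K_x\notin\Delta_0$, the image of $v$ in $X$ is zero. Then $c'$ is constant along $v$, and so is $c=\operatorname{pr}_Ec'$. Thus $v=0$. Each of the $\gamma$ points therefore contributes 1, which proves the claim.

By Theorem 8 and (4), it remains to show that the divisors $\mathcal E_j$ lying over bad points contribute $o(p^N)$.

(b) *A divisor of small size.* Apply Proposition 1 to the bundle of Lagrangians of $H$. Its conclusion persists modulo large $p$, and the section $x\mapsto\ker V_x$ is horizontal. Hence the locus $\{a(x)=a'\}$ in $U_k$ has codimension at least $\min(d,a'(a'+1)/2)$.

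Put
$$\Gamma=\{(x,W)\in\mathrm{Gr}_k:\ W\subset K_x,\ a(x)>a\}.$$
The part of $\Gamma$ over $\{a(x)=a'\}\subset U_k$ has codimension at least
$$\min\bigl(d,\ a'(a'+1)/2\bigr)+a(g-a').$$
Since $d=ag-a(a-1)/2$, we have
$$a'(a'+1)/2+a(g-a')=d+(a'-a)(a'-a+1)/2 .$$
So the codimension is at least $d+1$ when $a<a'<g$. Every component of $\Gamma$ which meets $\mathrm{Gr}|_U$ therefore has codimension at least $d+1$, or is the fibre over a point with $a(x)=g$.

The set $\Gamma$ is cut out by sections of a globally generated line bundle of class $A_1+pM_1$. Here $A_1$ is a fixed very ample class on $\mathrm{Gr}$, and $M_1$ is a fixed class coming from $X$. As $M_1^{d+1}=0$, Bézout's inequality shows that the degrees of the components of $\Gamma$ add up to $O(p^d)$.

An irreducible variety of dimension $r$ and degree $\delta$ imposes at most $\delta l^r+r$ conditions on the sections of $lA_1$. Put $s=\dim\mathrm{Gr}$. The components of codimension at least $d+1$ then impose $O(p^dl^{s-d-1})$ conditions, while $h^0(lA_1)\ge l^s/C$. Hence there is a divisor $\Delta_1\subset\mathrm{Gr}_k$ which contains these components and $\Delta_0$, and whose pull-back to $Y_k$ has size $O(p^{d/(d+1)})$.

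(c) *Bad points covered by $\Delta_1$.* Let $x_0$ be a bad point with $a(x_0)=a$ or $a(x_0)<g$. The Grassmannian of $a$-dimensional subspaces of $K_{x_0}$ is contained in $\Delta_1$.

Let $\mathcal E_j$ lie over $x_0$, and take a test arc. By Theorem 4, the number $m'=\min(m_j,\operatorname{ord}(x))$ is at least $m_j/C$. Modulo $t^{m'}$ the arc $x$ is constant, and $E_a\subset c'_g=\ker V$. So modulo $t^{m'}$ the induced arc in $\mathrm{Gr}$ lies in the Grassmannian of $K_{x_0}$. Therefore $m_j\le C\operatorname{ord}_{\mathcal E_j}\Delta_1$. By Lemma 7 these points contribute $o(p^N)$.

(d) *Bad points with $a(x)=g>a$.* In this case $d<n$, and $\ker V_x=E_x$. We use an auxiliary polynomial, after Stepanov [St].

Let $R_j$ be the bundle on $X^\circ$ whose fibre at $x$ is $H^0(\mathrm{LG}(H_x),(\det\mathcal L^*)^j)$. It has rank at least $j^n/C$. Its connection is irreducible, by the Borel–Weil theorem and the density of the monodromy.

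Choose commuting coordinate vector fields on an open subset of $X^\circ$. Consider the rational sections $\Phi$ of $R_j$ such that $\nabla^\alpha\Phi$ vanishes at the Lagrangian $E$ for all $|\alpha|<l$. By the Leibniz rule they form a vector space over the function field, of codimension at most $l^d$. Let $\varepsilon>0$. Since $d<n$, we can choose $j$ and $l$ with $j<\varepsilon l$ for which this space contains an element $\Phi\neq0$.

By irreducibility, finitely many derivatives of $\Phi$ span $R_j$ on a dense open set. Choose a fixed divisor $\partial'\subset X$ outside which this holds, $\Phi$ is regular, and the coordinates are defined.

Now let $p$ be large, and put $f=\Phi(\ker V)$. This is a section of $(\det E)^{jp}$, with poles bounded by a fixed divisor. Because $\ker V$ is horizontal, the derivatives of $f$ are the $(\nabla^\alpha\Phi)(\ker V)$. These do not all vanish, so $f\ne0$. At a point outside $\partial'$ with $\ker V=E$, all derivatives of order less than $l$ vanish. As $l<p$, the section $f$ has multiplicity at least $l$ there.

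Let $\Delta_2$ be the sum of $\partial'$ and $1/l$ times the zero divisor of $f$. It has multiplicity at least 1 at each point under consideration, and its pull-back to $Y_k$ has size at most $C\varepsilon p+O_\varepsilon(1)$. If $\mathcal E_j$ lies over such a point, Theorem 4 gives $m_j\le C\operatorname{ord}_{\mathcal E_j}\Delta_2$. By Lemma 7, these points contribute at most $C\varepsilon p^N+O_\varepsilon(p^{N-1})$, with $C$ independent of $\varepsilon$. This is $o(p^N)$, and the first assertion is proved.

(e) *The leading term.* The class of $\{L\supset E_a\}$ in $\mathrm{LG}$ is $c_g\cdots c_{g-a+1}$ of $\mathcal L^*$. A polynomial in the Chern classes which vanishes on $\mathrm{LG}$ has zero Chern form on $X^\circ$, as in the proof of Proposition 5. So Proposition 6 gives
$$M_p(S_a)\sim\frac{p^N}{\gamma}\int_X\lambda_g\lambda_{g-1}\cdots\lambda_{g-a+1}.\tag{6}$$
When $a=1$, the equations (5) with $c'=D(c)$ say that $E_{j+1}=E\cap V^{-1}(E_j^{(p)})$ for all $j$. They determine the flag, so $\gamma=1$. In this case $N=g(g+1)/2$, which gives the last assertion. Q.E.D.

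The stratum $S_3$ has codimension $3g-3$. We obtain the following count of curves, in which $B_{2i}$ denotes a Bernoulli number.

**Corollary 10.** *Let $g\ge3$. Put $\epsilon_g=g$ if $3\mid g$, and $\epsilon_g=\lfloor(g+1)/3\rfloor$ otherwise. Let $U$ be any sufficiently small dense open subset of $\mathcal M_{g,\mathbf Q}$. Then the number of curves in $U(\bar{\mathbf F}_p)$ of Ekedahl–Oort type $(g,g-1,g-2)$ is asymptotic to*
$$\frac{|B_{2g-2}B_{2g}|}{8g(g-1)\,(2g-2)!}\;p^{(g-1)(g+6)/2-\epsilon_g}.$$

*Proof.* We may assume that the curves in $U$ have no non-trivial automorphisms. Adding a level structure multiplies the count and the Chern numbers by the same factor. So we may apply Theorem 9 and (6). We have $N=(g-1)(g+6)/2$. By [FP], the coefficient in the statement is $\int_{\overline{\mathcal M}_g}\lambda_g\lambda_{g-1}\lambda_{g-2}$.

It remains to compute $\gamma$ (cf. [EG]). By (5), it is the number of flags satisfying
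$$V(E_{j+3})=E_j^{(p)}\quad(0\le j\le g-3),\qquad E_i^\perp=V^{-1}(E_{g-i}^{(p)})\quad(0\le i\le3).$$
Write $g=3q+\rho$ with $0\le\rho\le2$. The first set of equations fixes $E_j$ for $j\equiv0$ or $j\equiv g\pmod3$. It also determines the whole flag from the induced flags in $E_\rho$ and in $E_3/E_\rho$.

The second set says that these two flags are self-orthogonal for non-degenerate forms. The forms are sesquilinear for the $p^{q+1}$-th and the $p^q$-th power map respectively, and by Lang's theorem they are the standard Hermitian forms. For the $Q$-th power map, the number of self-orthogonal flags is $1$, $Q+1$ and $Q^3+1$ in dimensions 1, 2 and 3. Hence $\gamma=p^{\epsilon_g}+1$. Q.E.D.

**Remark.** For $g=3$ the corollary gives $p^6/1451520$. This agrees with the mass formula for superspecial abelian threefolds in [Ek], since the Torelli map has degree two. For $g=4,5,6$ the exponents are $14$, $20$ and $24$. In these three genera $S_3$ is contained in the supersingular locus [O], so the curves being counted are smooth, supersingular and of $a$-number 3. The existence of smooth supersingular curves of genus 5 and 6 in every characteristic is a theorem of Ray (see the introduction of arXiv:2612.46734).
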